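\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\ia}{\mathfrak{a}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ssp}[1]{{#1}^{\star\rm sp}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\trdeg}{trdeg}

\begin{document}

\title[Global reductions of closures]{Global reductions of closures and a conjecture of Lyubeznik}
\author{Claude}
\date{Autonomous unpublished manuscript}

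\begin{abstract}
We prove Lyubeznik's 1986 conjecture that if $A$ is a $d$-dimensional Noetherian ring with infinite residue fields, then every ideal of $A[X]$ has a reduction generated by $d+1$ elements. The theorem holds for modules, and over arbitrary residue fields it becomes a local-global principle. The method also applies to Frobenius, plus, and tight closures. In addition, we show that solid closure has a special decomposition in every characteristic.
\end{abstract}

\maketitle

\section{Introduction}
An ideal can often be generated up to closure by far fewer elements than it takes to generate the ideal itself. We use the following terminology, which comes from Northcott and Rees \cite{NR} for integral closure and from Epstein \cite{Ep-spread, Ep-sp} in general.

\begin{defn}
Let $F$ be a finitely generated free $R$-module. A \emph{closure operation} $c$ on its submodules is an order-preserving map $N \mapsto N^c$ with $N \subseteq N^c = (N^c)^c$. A \emph{$c$-reduction} of $M \subseteq F$ is a submodule $N \subseteq M$ with $N^c = M^c$. When $c$ is integral closure, $N$ is simply called a \emph{reduction}.

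We say that $M$ has \emph{rank at most $r$} if, for each minimal prime $\p$ of $R$, the image of $M$ in $F \otimes k(\p)$ spans a subspace of dimension at most $r$. Ideals have rank at most one.
\end{defn}

Over a local ring, the size of the smallest $c$-reductions is the subject of Epstein's theory of spreads and special parts. This paper concerns the same question for rings that are not local.

Two cases are classical. For the identity closure, Forster \cite{Fo} bounded the global number of generators in terms of the local ones. For the radical, Kronecker's argument shows that $\dim R+1$ elements suffice. In both cases one can do better over a polynomial ring $R = A[X]$. This is due to Sathaye \cite{Sa} and Mohan Kumar \cite{MK} in the first case, and to Storch \cite{St} and Eisenbud and Evans \cite{EE} in the second.

Lyubeznik \cite{Ly} proved that every ideal of a polynomial ring in $n$ variables over an infinite field has a reduction with $n$ generators. He proposed the following generalization.

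\begin{conj}[Lyubeznik]\label{conj}
Let $A$ be a Noetherian ring of dimension $d$ whose maximal ideals have infinite residue fields. Then every ideal of $A$, and every ideal of $A[X]$, has a reduction generated by $d+1$ elements.
\end{conj}

The statement for ideals of $A$ was settled by Katz \cite{Ka}. For $A[X]$, one can pass to an ideal $J$ such that $J/J^2$ has $d+1$ generators, and then try to lift them. The theorems of Mohan Kumar \cite{MK} and Mandal \cite{Man} do this for ideals of height at least two that contain a monic polynomial. Das and Sridharan \cite{DS} developed an obstruction theory for this lifting problem in height at least two. We know of no earlier proof of the whole conjecture.

Our main theorem puts no restriction on the ideal or on the residue fields, and it allows modules.

\begin{thm}\label{thm:main}
Let $A$ be a Noetherian ring of finite dimension $d$, let $R = A[X]$, and let $M \subseteq F$ have rank at most $r$. Let $n \geq d+r$. Then $M$ has a reduction generated by $n$ elements if and only if $M_\m$ has one for every maximal ideal $\m$ of $R$ with finite residue field. The local condition holds automatically for all but finitely many $\m$.

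In particular, Conjecture~\ref{conj} is true.
\end{thm}

The bound $d+r$ is sharp for every $A$, and the local condition cannot be omitted even for $R = \FF_q[x,y]$.

We deduce Theorem~\ref{thm:main} from a statement about a general class of closure operations (Theorem~\ref{thm:poly}), which includes Frobenius closure and plus closure. Its proof has two steps. The first is a general position argument on $\PP(M)$ that works over all residue fields. The second removes the finitely many points that general position leaves behind. It adapts Plumstead's patching method \cite{Pl} and uses theorems of Quillen and Suslin.

Tight closure needs a separate argument, based on special parts. The local fact required is the decomposition $I^* = I + I^{*\rm sp}$ of Huneke and Vraciu \cite{HV}, which was extended to non-normal domains in \cite{Ep-spread}. We prove it in a form that does not involve the Frobenius map, and so obtain it for Hochster's solid closure in equal characteristic zero and in mixed characteristic as well (Theorem~\ref{thm:solid}). Our global result for tight closure (Theorem~\ref{thm:tight}) is less complete than the others, since it assumes an uncountable ground field.

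\emph{Throughout, $R$ and $A$ are Noetherian rings of finite Krull dimension, and $M$ is a submodule of a finitely generated free $R$-module $F$.}

\section{Carriers of closures}
Let $\PP(M) = \Proj \Sym M$, with its projection $\pi \colon \PP(M) \to \Spec R$. Elements of $M$ are sections of $\mathcal{O}(1)$. Evaluation at a point $z$ over $\p$ is a nonzero $R$-linear map from $M$ to a one-dimensional vector space over $k(z)$, and it kills $\p M$. The common zero locus of a submodule $N \subseteq M$ is $V(N) = \PP(M/N)$, and $\pi(V(N)) = \Supp M/N$.

\begin{defn}
A closed set $Z \subseteq \PP(M)$ is a \emph{carrier of $c$ for $M$} if a submodule $N \subseteq M$ is a $c$-reduction exactly when $V(N) \cap Z = \emptyset$.

For a closed set $Z \subseteq \PP(M)$ and a prime $\p$, let $Z_\p$ be the fiber over $\p$, and put
\begin{itemize}
\item $\ell(\p) = 1 + \dim Z_\p$, with $\ell(\p) = 0$ if the fiber is empty;
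\item $\lambda(\p) = $ the least number of elements of $M$ that have no common zero on $Z_\p$.
\end{itemize}
\end{defn}

Since $Z_\p$ is projective over $k(\p)$, we have $\lambda(\p) \geq \ell(\p)$.

Write $R[N]$ for the subalgebra of $\Sym F$ generated by $N$. The \emph{integral closure} of $N$ consists of the elements of $F$ that are integral over $R[N]$. For $F=R$ this is the usual notion. If $B$ is an $R$-algebra, write $NB$ for the $B$-span of $N$ in $F \otimes B$, and $N^B$ for its preimage in $F$.

\begin{lemma}\label{lem:carriers}
\begin{enumerate}
\item $\Proj R[M]$ is a carrier of integral closure for $M$.
\item If $B$ is integral over $R$, then the image of $\PP(MB) \to \PP(M)$ is a carrier of $N \mapsto N^B$ for $M$.
\end{enumerate}
In both cases, $\lambda(\p)$ is the least number of generators of a reduction of $M_\p$ for the corresponding closure over $R_\p$.
\end{lemma}

\begin{proof}
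The graded ring $R[M]$ is integral over $R[N]$ if and only if $R[M]/NR[M]$ vanishes in large degrees. This says that $V(N)$ misses $\Proj R[M]$, which proves (1).

In (2), $\PP(MB)$ is closed in $\PP(M) \times_{\Spec R} \Spec B$. So its map to $\PP(M)$ is integral and has closed image $Z$. Now $V(N) \cap Z$ is empty if and only if $\PP(MB/NB)$ is empty. As $MB$ is finitely generated over $B$, this means that $NB = MB$, that is, $N^B = M^B$.

Both constructions commute with localization. Since $\pi$ is a closed map, a closed set that misses the fiber over $\p$ has no points over $\Spec R_\p$. This gives the last statement.
\end{proof}

Our rings need not be catenary, so we measure dimensions as follows. The \emph{weight} of a point $z \in \PP(M)$ over $\p$ is
\[
w(z) = \dim R/\p + \trdeg_{k(\p)} k(z).
\]
If $Z_\p \neq \emptyset$, the largest weight on $Z_\p$ is $\dim R/\p + \ell(\p) - 1$.

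\begin{lemma}\label{lem:weight}
If $z'$ is a specialization of $z$ and $z' \neq z$, then $w(z') < w(z)$.
\end{lemma}

\begin{proof}
Let $\p \subseteq \p'$ be the images of $z$ and $z'$. Apply the dimension inequality \cite[Theorem 15.5]{Mat} to an affine neighborhood of $z'$ in the closure of $z$. It gives
\[
1 + \trdeg_{k(\p')} k(z') \leq \hgt(\p'/\p) + \trdeg_{k(\p)} k(z).
\]
Now add $\dim R/\p'$ to both sides, and use that $\hgt(\p'/\p) + \dim R/\p' \leq \dim R/\p$.
\end{proof}

\section{General position}
Small residue fields obstruct the choice of general elements. The next three lemmas confine this problem to finitely many maximal ideals, which are fixed before any choice is made.

\begin{lemma}\label{lem:small}
For each integer $b$, there are only finitely many primes $\p$ with $|R/\p| \leq b$, and they are maximal.
\end{lemma}

\begin{proof}
If $|R/\p| = q$ is finite, then $R/\p$ is a field, and $\p$ contains the ideal $\ia_q = (a^q - a \mid a \in R)$. Any domain that is a quotient of $R/\ia_q$ has at most $q$ elements. Hence $R/\ia_q$ is Noetherian of dimension zero, and it has finitely many primes.
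\end{proof}

\begin{lemma}\label{lem:bezout}
Let $Z \subseteq \PP(M)$ be closed. There is an integer $b(Z)$ such that, for every prime $\p$ and every $N \subseteq M$, the set $Z_\p \cap V(N)$ has at most $b(Z)$ irreducible components.
\end{lemma}

\begin{proof}
Generators of $M$ embed $\PP(M)$ in a projective space over $R$. There $Z$ is the zero set of finitely many forms of positive degree. Let $b(Z)$ be the product of their degrees. The set $Z_\p \cap V(N)$ is defined over $k(\p)$ by these forms together with linear forms, so B\'ezout's inequality \cite[Example 12.3.1]{Fu} applies.
\end{proof}

\begin{lemma}\label{lem:avoid}
Let $z_1, \dotsc, z_u \in \PP(M)$, and let $\ia$ be an ideal contained in none of the primes $\pi(z_i)$. Suppose that for each prime $\p$, fewer than $|R/\p|$ of the $z_i$ lie over $\p$. Then every coset of $\ia M$ in $M$ contains an element that vanishes at none of the $z_i$.
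\end{lemma}

\begin{proof}
Number the points so that $\pi(z_i)$ is not properly contained in $\pi(z_j)$ when $i<j$. Suppose that $f$ is in the coset, and that it vanishes at $z_j$ but not at $z_1, \dotsc, z_{j-1}$. Put $\p = \pi(z_j)$.

By the numbering, there is an $a \in \ia \setminus \p$ that lies in every $\pi(z_i) \neq \p$ with $i<j$. Choose $y \in M$ not vanishing at $z_j$, and consider $f + xay$ for $x \in R$. At the earlier points not over $\p$, it has the same value as $f$. Each of the points $z_1, \dotsc, z_j$ over $\p$ excludes at most one class of $x$ modulo $\p$. So for some $x$ it vanishes at none of $z_1, \dotsc, z_j$, and we finish by induction.
\end{proof}

\begin{cor}\label{cor:almostall}
For a closed set $Z \subseteq \PP(M)$, we have $\lambda(\p) = \ell(\p)$ outside a finite set of maximal ideals with finite residue field.
\end{cor}

\begin{proof}
Suppose that $|R/\p| > b(Z)$. Lemma~\ref{lem:avoid} gives an element that does not vanish at any generic point of $Z_\p \cap V(N)$. Adding it to $N$ lowers the dimension of this set. Starting from $N=0$, we reach the empty set in $\ell(\p)$ steps. Lemma~\ref{lem:small} accounts for the other primes.
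\end{proof}

Say that $z$ has \emph{height at least $n$ in $Z$} if it is the last term of a chain of $n$ proper specializations within $Z$.

\begin{prop}\label{prop:gp}
Let $Z^0, \dotsc, Z^u$ be closed subsets of $\PP(M)$. There is a finite set $\Sigma$ of maximal ideals with finite residue field that has the following property. For any $g_1, \dotsc, g_n \in M$, there are $f_1, \dotsc, f_n \in M$ such that
\begin{enumerate}
\item $f_i \equiv g_i$ modulo $\m M$ for all $i$ and all $\m \in \Sigma$;
\item for each $j$, every point of $Z^j \cap V(f_1, \dotsc, f_n)$ not lying over $\Sigma$ has height at least $n$ in $Z^j$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $b = \sum_j b(Z^j)$. Let $\Sigma$ be the set of primes with $|R/\p| \leq b$, and let $\ia$ be their product.

Suppose that $f_1, \dotsc, f_{i-1}$ have been chosen. Consider those generic points of the sets $Z^j \cap V(f_1, \dotsc, f_{i-1})$ that do not lie over $\Sigma$. There are finitely many. Each is also a generic point of its fiber, so at most $b$ of them lie over any one prime. By Lemma~\ref{lem:avoid}, we can choose $f_i \in g_i + \ia M$ vanishing at none of them.

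We check (2) for $f_1, \dotsc, f_i$ by induction on $i$. Let $z$ be a point of $Z^j \cap V(f_1, \dotsc, f_i)$ not over $\Sigma$. It is a specialization of a generic point $z'$ of $Z^j \cap V(f_1, \dotsc, f_{i-1})$. Since $\Sigma$ is closed, $z'$ is not over $\Sigma$. So $z'$ has height at least $i-1$. Also $z' \neq z$, because $f_i$ vanishes at $z$ but not at $z'$.
\end{proof}

We obtain an analogue of Forster's theorem.

\begin{thm}\label{thm:forster}
Let $Z$ be a carrier of $c$ for $M$. Suppose that $n \geq \ell(\p) + \dim R/\p$ whenever $\ell(\p)>0$, and that $n \geq \lambda(\m)$ whenever $R/\m$ is a finite field. Then $M$ has a $c$-reduction generated by $n$ elements.
\end{thm}

\begin{proof}
Apply Proposition~\ref{prop:gp} to $Z$. By the Chinese remainder theorem, we can choose $g_1, \dotsc, g_n$ with no common zero on $Z_\m$ for any $\m \in \Sigma$. The $f_i$ have the same property. A common zero elsewhere on $Z$ would have height at least $n$. This contradicts Lemma~\ref{lem:weight}, because all weights on $Z$ lie between $0$ and $n-1$.
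\end{proof}

\section{Polynomial rings}
In this section, $R = A[X]$ and $d = \dim A$. Let $E_n$ denote the group generated by the elementary $n \times n$ matrices. We need two known results.

\begin{thm}[{Suslin \cite[Theorem 2.6]{Su}}]\label{thm:suslin}
If $C$ is Noetherian and $m \geq \max\{3, \dim C + 2\}$, then $E_m(C[X])$ acts transitively on the unimodular rows of length $m$ over $C[X]$.
\end{thm}

If $C$ is a domain, it is enough that $m \geq \dim C + 2$. Indeed, when $m=2$ the ring $C$ is a field, and the Euclidean algorithm applies.

\begin{lemma}[Quillen \cite{Qu}]\label{lem:quillen}
If $sR + tR = R$, then every $\varepsilon \in E_n(R_{st})$ is a product $\alpha\beta$, where $\alpha$ comes from $GL_n(R_t)$ and $\beta$ comes from $GL_n(R_s)$.
\end{lemma}

\begin{proof}
As $\varepsilon$ is elementary, there is a $\theta(T) \in GL_n(R_{st}[T])$ with $\theta(0) = 1$ and $\theta(1) = \varepsilon$. For large $j$, choose $a \in t^jR$ with $1-a \in s^jR$. By \cite[Lemma 1]{Qu}, $\theta(T)\theta(aT)^{-1}$ comes from $GL_n(R_t[T])$, and $\theta(aT)$ comes from $GL_n(R_s[T])$. Now set $T=1$.
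\end{proof}

Suppose for the moment that $A$ is reduced, with minimal primes $\q_1, \dotsc, \q_u$. Call a nonzerodivisor $s \in A$ \emph{good for $M$} if
\[
A_s = \prod_j A_j \quad \text{and} \quad M_s = \prod_j M_j,
\]
where $A_j = (A/\q_j)_s$ and $M_j$ is free over $A_j[X]$, say of rank $r_j$. Good elements exist. To see this, invert all the nonzerodivisors of $A$. Then $R$ becomes a product of principal ideal domains, and $M$ becomes free over each factor. Only finitely many denominators are involved.

\begin{prop}\label{prop:patch}
Let $A$ be reduced, let $M$ have rank at most $r$, and let $s$ be good for $M$. Let $N \subseteq M$ be generated by $n \geq d+r$ elements. Suppose that the primes in $\Supp M/N$ that do not contain $s$ lie over finitely many maximal ideals of $A$.

Then there is a submodule $N' \subseteq M$, generated by $n$ elements, such that $N'_s = M_s$ and $N'_\p = N_\p$ for every prime $\p$ containing $s$.
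\end{prop}

\begin{proof}
Let $f \in M^n$ be a row of generators of $N$, and put $W = 1+sA$. The finitely many maximal ideals in the hypothesis do not contain $s$. So some $t \in W$ lies in all of them, and then $N_{st} = M_{st}$.

Put $C_j = W^{-1}A_j$. A prime of $A$ that survives in $C_j$ does not contain $s$ and is not comaximal with $s$, so it is not maximal. Hence $C_j$ is either zero or a domain of dimension at most $d-1$.

Suppose that $C_j \neq 0$ and $r_j>0$. In terms of a basis of $M_j$, the row $f$ gives a surjective $r_j \times n$ matrix over $C_j[X]$. Its first row is unimodular. By Theorem~\ref{thm:suslin} and the remark after it, elementary column operations turn this row into $(1,0,\dotsc,0)$. Deleting the first row and column leaves a surjective matrix, and we repeat. This is allowed because every row we meet has length at least
\[
n - r_j + 1 \geq d+1 \geq \dim C_j + 2.
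\]
We arrive at a matrix $(L \mid 0)$ with $L$ lower unitriangular. Further elementary column operations make $L$ the identity.

Let $g \in M_s^n$ be the row whose $j$th component is the chosen basis of $M_j$ followed by zeros. It generates $M_s$. We have found an element $\varepsilon$ of $\prod_j E_n(C_j[X]) = E_n(W^{-1}R_s)$ with $f\varepsilon = g$. After multiplying $t$ by an element of $W$, we may assume that $\varepsilon \in E_n(R_{st})$ and that $f\varepsilon = g$ in $M_{st}^n$.

Write $\varepsilon = \alpha\beta$ as in Lemma~\ref{lem:quillen}. The rows $f\alpha \in M_t^n$ and $g\beta^{-1} \in M_s^n$ agree in $M_{st}^n$. Since $s$ and $t$ are comaximal, they come from a single row in $M^n$. The submodule $N'$ generated by this row satisfies $N'_s = M_s$ and $N'_t = N_t$. Finally, a prime that contains $s$ does not contain $t$.
\end{proof}

Now let $A$ be arbitrary again. Let $\mathfrak{N}$ be the nilradical of $R$. Let $\mathcal{P}$ be the set of primes of $R$ whose contraction to $A$ is not a minimal prime.

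\begin{thm}\label{thm:poly}
Let $M$ have rank at most $r$, let $Z$ be a carrier of $c$ for $M$, and assume that $\mathfrak{N}F \subseteq 0^c$. Suppose that
\begin{enumerate}[\rm (a)]
\item $n \geq d+r$;
\item $n \geq \ell(\p) + \dim R/\p$ for all $\p \in \mathcal{P}$ with $\ell(\p)>0$;
\item $n \geq \lambda(\m)$ for all $\m \in \mathcal{P}$ with $R/\m$ finite.
\end{enumerate}
Then $M$ has a $c$-reduction generated by $n$ elements.
\end{thm}

\begin{proof}
Put $M_0 = M \cap \mathfrak{N}F$. Then $(N+M_0)^c = N^c$ for every $N \subseteq M$. So it is enough to find $n$ elements with no common zero on $Z \cap V(M_0)$. We may therefore replace $A$ by $A_{\rm red}$, the module $M$ by $M/M_0 \subseteq F/\mathfrak{N}F$, and the set $Z$ by $Z \cap \PP(M/M_0)$. This does not increase $\ell$ or $\lambda$.

So assume that $A$ is reduced, and let $s$ be good for $M$. Let $Z^0$ be the part of $Z$ lying over primes that contain $s$. All such primes belong to $\mathcal{P}$. For $1 \leq j \leq u$, let $Z^j$ be the closure of the open set $\PP(M_j)$ in $\PP(M)$. Apply Proposition~\ref{prop:gp} to these sets. By (c), we can choose the $g_i$ to have no common zero on $Z^0$ over $\Sigma$. Let $N$ be generated by the resulting $f_1, \dotsc, f_n$. By (b), all weights on $Z^0$ are less than $n$. As in the proof of Theorem~\ref{thm:forster}, we get
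\begin{equation}\label{eq:Z0}
V(N) \cap Z^0 = \emptyset.
\end{equation}

Let $\p \in \Supp M/N$ with $s \notin \p$. We claim that $\p$ and $\p \cap A$ are both maximal. If $\p \in \Sigma$, this holds because their quotient rings are finite domains.

Otherwise, choose a point $z \in V(N)$ over $\p$. It lies in $\PP(M_j) \cong \PP^{r_j-1}_{A_j[X]}$ for some $j$, and it has height at least $n$ there. By \cite[Theorem 15.1]{Mat},
\[
d+r \leq n \leq \hgt \p + r_j - 1.
\]
Thus $\hgt \p \geq d+1 = \dim R$, and $\hgt(\p \cap A) \geq \hgt \p - 1 \geq d$. This proves the claim.

By the claim, every such $\p$ is a minimal prime of $M/N$, so there are finitely many of them. Hence Proposition~\ref{prop:patch} applies and gives an $n$-generated submodule $N'$. The set $V(N')$ has no points over the primes not containing $s$, and it agrees with $V(N)$ over the others. By (\ref{eq:Z0}), it misses $Z$.
\end{proof}

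\section{Integral closure and Lyubeznik's conjecture}
In this section, $Z = \Proj R[M]$. For an ideal $I \subseteq \p$, the number $\ell(\p)$ is then the analytic spread of $I_\p$.

\begin{lemma}\label{lem:rees}
Let $M$ have rank at most $r$. If $\ell(\p)>0$, then
\[
\ell(\p) + \dim R/\p \leq \dim R + r.
\]
The inequality is strict if $\p$ is not a minimal prime of $R$.
\end{lemma}

\begin{proof}
Every minimal prime of $R[M]$ is contracted from a minimal prime $\q \Sym F$ of $\Sym F$, where $\q$ is a minimal prime of $R$. The corresponding quotient of $R[M]$ is generated over $R/\q$ by linear forms that span a space of dimension at most $r$ over $k(\q)$. So every generic point of $Z$ lies over a minimal prime of $R$ and has weight at most $\dim R + r - 1$. Now apply Lemma~\ref{lem:weight}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Reductions localize, so the local condition is necessary. For the converse we check the hypotheses of Theorem~\ref{thm:poly}. Elements of $\mathfrak{N}F$ are nilpotent in $\Sym F$, so they lie in the integral closure of $0$. Condition (a) is assumed. Condition (b) follows from Lemma~\ref{lem:rees}, since $\dim R = d+1$ and the primes in $\mathcal{P}$ are not minimal. Condition (c) follows from the local condition, by Lemma~\ref{lem:carriers}.

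No maximal ideal of $A[X]$ is a minimal prime. So Lemma~\ref{lem:rees} gives $\ell(\m) \leq d+r$ for every maximal ideal $\m$. By Corollary~\ref{cor:almostall}, the local condition holds for all but finitely many $\m$.

If $R/\m$ is finite, then $\m \cap A$ is a maximal ideal with finite residue field. Under the hypothesis of Conjecture~\ref{conj}, the local condition is therefore empty. Taking $r=1$ proves the conjecture for $A[X]$. Katz's statement for ideals of $A$ follows in the same way from Theorem~\ref{thm:forster} and Lemma~\ref{lem:rees}.
\end{proof}

The local condition disappears when one passes to a power. This strengthens the theorem of Storch and Eisenbud--Evans.

\begin{cor}
Let $A$ be any Noetherian ring of dimension $d$. For every ideal $I$ of $A[X]$, some power of $I$ has a reduction generated by $d+1$ elements.
\end{cor}

\begin{proof}
If $f_1, \dotsc, f_n$ generate a reduction of an ideal, then their $e$th powers generate a reduction of its $e$th power. For all but finitely many maximal ideals $\m$, the ideal $I_\m$ has a reduction with $d+1$ generators.

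For each remaining $\m$, the fiber ring $\bigoplus_i I^i/\m I^i$ has dimension $\ell(\m) \leq d+1$. It has a homogeneous system of parameters whose members have a common degree $e_\m$, and these lift to generators of a reduction of $I_\m^{e_\m}$. Let $e$ be a common multiple of the $e_\m$, and apply Theorem~\ref{thm:main} to $I^e$.
\end{proof}

The bound in Theorem~\ref{thm:main} is attained for every $A$ and every $r \geq 1$. Take a maximal ideal $\m$ of height $d+1$, and let $M = \m \oplus R^{r-1}$. Then $R[M] \otimes R/\m$ is a polynomial ring in $r-1$ variables over $\operatorname{gr}_\m R$, so $\ell(\m) = d+r$. The saving of one generator over Theorem~\ref{thm:forster} is not possible for general rings, as a nonprincipal ideal of a Dedekind domain shows.

The local condition can fail for any given $n$; compare \cite{FO}. For each $P \in \PP^n(\FF_q)$, choose a monic irreducible $g_P \in \FF_q[x]$, all of them distinct. Choose a vector in $\FF_q[x]^{n+1}$ that is congruent modulo each $g_P$ to a coordinate vector of $P$. Divide by the greatest common divisor of its entries and homogenize. This gives forms $u_0, \dotsc, u_n \in \FF_q[x,y]$ of one degree. They map $\PP^1$ onto a curve in $\PP^n$ that contains every rational point.

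For $I = (u_0, \dotsc, u_n)$ and $\m = (x,y)$, this curve is $Z_\m$. Any $n$ linear forms over $\FF_q$ have a common rational zero in $\PP^n$. Hence $I$ has no reduction with $n$ generators.

\section{Frobenius closure and plus closure}
In characteristic $p$, Frobenius closure is the operation $N \mapsto N^B$, where $B$ is the perfection of $R$. For a domain, plus closure is obtained by taking $B = R^+$, the integral closure of $R$ in an algebraic closure of its fraction field. In the following cases, finite residue fields impose no condition.

\begin{cor}
Let $R = A[X]$ with $\dim A = d$, and let $M$ have rank at most $r$. Let $c$ be Frobenius closure, with $A$ of prime characteristic, or plus closure, with $A$ a normal domain. Write $\ell^c(\p)$ for the least number of generators of a $c$-reduction of $M_\p$. Then $M$ has a $c$-reduction generated by
\[
\max\bigl( \{d+r\} \cup \{ \ell^c(\p) + \dim R/\p \mid \p \in \mathcal{P} \} \bigr)
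\]
elements.
\end{cor}

\begin{proof}
Use the carrier of Lemma~\ref{lem:carriers}(2). We have $\mathfrak{N}F \subseteq 0^c$ because $B$ is reduced. Moreover $\ell(\p) \leq \lambda(\p) = \ell^c(\p)$. So the stated number satisfies (a), (b), and (c) of Theorem~\ref{thm:poly}.
\end{proof}

For Frobenius closure, $\ell^c(\p)$ is the $F$-spread of \cite{Ep-sp}, where it is shown to be the number of generators of $M_\p^{[q]}$ for large $q$. The same proof with $B=R$ reduced recovers the theorem of Sathaye and Mohan Kumar for submodules of free modules.

\section{The special part of solid closure}
In this section, $(R,\m,k)$ is a complete local domain of any characteristic, of dimension $h \geq 1$.

An $R$-algebra $B$ is \emph{solid} if there is a nonzero $R$-linear map $\phi \colon B \to R$. This is equivalent to $H^h_\m(B) \neq 0$ \cite[Corollary 2.4]{Ho}. The \emph{solid closure} $I^\star$ of an ideal $I$ consists of the elements of $R$ that lie in $IB$ for some solid $B$. In prime characteristic it equals tight closure \cite[Theorem 8.6]{Ho}. Tensor products of solid algebras are solid, so for a given $I$ there is a single solid $B$ with $I^\star B = IB$.

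We say that a decreasing sequence of ideals of $R$ \emph{tends to zero} if each power of $\m$ contains one of them. By Chevalley's lemma, this holds as soon as their intersection is zero. The next definition takes the place of Vraciu's special tight closure \cite{Vr}.

\begin{defn}
A \emph{pointed solid algebra} is a triple $(B,\n,\phi)$, where $B$ is an $R$-algebra, $\phi \colon B \to R$ is a nonzero $R$-linear map, and $\n \supseteq \m B$ is an ideal of $B$ such that the ideals $\phi(\n^N)$ tend to zero. The \emph{special part of the solid closure} of $I$ is
\[
\ssp{I} = \{ g \in R \mid g \in \n I B \text{ for some pointed solid algebra } (B,\n,\phi) \}.
\]
\end{defn}

Every solid algebra is pointed by $\n = \m B$. The tensor product of two pointed solid algebras is pointed by $\phi \otimes \phi'$ and the ideal generated by $\n$ and $\n'$. We first verify Epstein's axioms \cite[Section 2]{Ep-sp}.

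\begin{prop}\label{prop:axioms}
For all ideals $I$ and $J$:
\begin{enumerate}
\item $\ssp{I}$ is an ideal;
\item $\m I \subseteq \ssp{I} \subseteq I^\star$;
\item $\ssp{(I^\star)} = \ssp{I} = (\ssp{I})^\star$;
\item if $J \subseteq I \subseteq (J + \ssp{I})^\star$, then $I \subseteq J^\star$.
\end{enumerate}
\end{prop}

\begin{proof}
By taking tensor products, any finite list of memberships in solid closures and their special parts can be realized in one pointed solid algebra. This gives (1) and (3), and (2) is clear.

For (4), it gives a triple with $IB \subseteq JB + \n IB$. By the determinant trick, $(1-a)IB \subseteq JB$ for some $a \in \n$. As $R$ is complete, $\phi$ extends to $\widehat{B} = \varprojlim B/\n^N$, so $\widehat{B}$ is solid. Since $1-a$ is a unit in $\widehat{B}$, we have $I \subseteq J\widehat{B}$.
\end{proof}

The key step is the next lemma. It says that an element which is close to a second copy of itself is close to a constant.

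\begin{lemma}\label{lem:const}
Assume that $k$ is algebraically closed. Let $\phi \colon B \to R$ be a nonzero $R$-linear map, let $T \in B$, and put $\delta = T \otimes 1 - 1 \otimes T \in C = B \otimes_R B$. If $C[1/\delta]$ is not solid, then there is an $a \in R$ such that the ideals $\phi((T-a)^N B)$ tend to zero.
\end{lemma}

\begin{proof}
Let $H = H^h_\m(R)$. The hypothesis says that each element of $H \otimes C = H^h_\m(C)$ is killed by a power of $\delta$. If $\eta \otimes \delta^N = 0$, then $\eta$ is killed by the ideal $\mathfrak{d}_N = (\phi \otimes \phi)(\delta^N C)$. The module $H$ is faithful, since its Matlis dual is the canonical module of a domain. Hence $\bigcap_N \mathfrak{d}_N = 0$, and the $\mathfrak{d}_N$ tend to zero.

Choose a discrete valuation ring $(V,\m_V)$ of the fraction field that dominates $R$. Let $v$ be its valuation and $L \supseteq k$ its residue field. Choose $b_0 \in B$ with $\mu = v(\phi(b_0))$ as small as possible. Let $a_j \in L$ be the residue of $\phi(b_0T^j)/\phi(b_0)$. As $\phi(B)$ is a finitely generated ideal, the $a_j$ span a finite-dimensional $k$-subspace $U$ of $L$.

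Define an $L$-linear map $\Lambda \colon L[y] \to L$ by $\Lambda(y^j) = a_j$. Let $\ia$ be the largest ideal contained in its kernel, and put $D = L[y]/\ia$. Then $D \neq 0$, since $a_0 = 1$. The bilinear form $(g,g') \mapsto \Lambda(gg')$ on $D$ has zero kernel, and so does its tensor square on $D \otimes_L D$.

For large $N$ we have $v(\mathfrak{d}_N) > 2\mu$. Then $\Lambda \otimes \Lambda$ vanishes on the ideal generated by $(y \otimes 1 - 1 \otimes y)^N$. It follows that $y \otimes 1 - 1 \otimes y$ is nilpotent in $D \otimes_L D$. Therefore $\ia \neq 0$, and its monic generator has only one root in $\overline{L}$. Write this generator as $(y-\rho)^e$.

We claim that $\rho \in k$. If not, $\rho$ is transcendental over $k$. Then the finitely generated field $k(U,\rho)$ has a discrete valuation $\nu$ that is trivial on $k$ and has $\nu(\rho)>0$. Extending $\Lambda$ to $\overline{L}[y]$, we have for $j \geq e$
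\[
a_j = \sum_{i<e} \binom{j}{i} \rho^{j-i} \Lambda\bigl((y-\rho)^i\bigr).
\]
So $\nu(a_j) \to \infty$. But $\nu$ takes only finitely many values on $U$, so $a_j = 0$ for large $j$. Then $\ia$ contains a power of $y$ and $\rho = 0$, a contradiction.

Lift $\rho$ to $a \in R$, and replace $T$ by $T-a$. This does not change $\delta$, and now $\ia = (y^e)$. Put $b_1 = b_0T^{e-1}$. Then $v(\phi(b_1)) = \mu$, and $v(\phi(b_1T^j)) > \mu$ for $j \geq 1$. So the polynomial
\[
P_N(y) = \sum_{j=0}^N (-1)^j \binom{N}{j} \frac{\phi(b_1T^j)}{\phi(b_1)}\, y^{N-j}
\]
lies in $V[y]$ and is congruent to $y^N$ modulo $\m_V$. Extend $\phi$ to a $V$-linear map $V \otimes_R B \to V$. For $b \in B$,
\[
\phi\bigl(bP_N(T)\bigr) = \frac{(\phi \otimes \phi)\bigl(\delta^N (b \otimes b_1)\bigr)}{\phi(b_1)}.
\]

Given $j$, choose $N$ with $v(\mathfrak{d}_N) \geq j+\mu$. Then $\phi$ maps the ideal of $V \otimes_R B$ generated by $P_N(T)$ into $\m_V^j$. Since $y^{Nj} \in (P_N) + \m_V^j V[y]$, we get $\phi(T^{Nj}B) \subseteq \m_V^j \cap R$. The ideals $\m_V^j \cap R$ tend to zero, which completes the proof.
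\end{proof}

\begin{thm}\label{thm:solid}
If $k$ is algebraically closed, then $I^\star = I + \ssp{I}$ for every ideal $I$. An ideal $J \subseteq I$ is a $\star$-reduction of $I$ if and only if it maps onto the $k$-vector space $I/(I \cap \ssp{I})$. In particular, all minimal $\star$-reductions of $I$ have the same number of generators, namely the dimension of this space.
\end{thm}

\begin{proof}
Choose $f_1, \dotsc, f_n \in I$ generating a $\star$-reduction, with $n$ as small as possible. Then no $f_i$ is in the solid closure of the ideal generated by the others. Let $g \in I^\star$, and write $g = \sum_i T_if_i$ in a solid algebra $B$ with nonzero functional $\phi$.

Put $\delta_i = T_i \otimes 1 - 1 \otimes T_i$. In $B \otimes_R B$ we have $\sum_i \delta_i f_i = 0$. After inverting $\delta_i$, the element $f_i$ lies in the ideal generated by the others. So $(B \otimes_R B)[1/\delta_i]$ is not solid. Let $a_i \in R$ be the element that Lemma~\ref{lem:const} gives for $T_i$, and put $\n = \m B + (T_1-a_1, \dotsc, T_n-a_n)$. Since
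\[
\n^{(n+1)N} \subseteq \m^N B + \sum_i (T_i-a_i)^N B,
\]
the triple $(B,\n,\phi)$ is a pointed solid algebra. As $g - \sum_i a_if_i \in \n IB$, we conclude that $g \in I + \ssp{I}$.

If $J$ is a $\star$-reduction of $I$, then $I \subseteq J^\star = J + \ssp{J} = J + \ssp{I}$ by Proposition~\ref{prop:axioms}(3). So $J$ maps onto $I/(I \cap \ssp{I})$. The converse is Proposition~\ref{prop:axioms}(4). Thus the minimal $\star$-reductions are generated by lifts of bases of this space, and the last statement follows.
\end{proof}

Recall from \cite{Ep-sp} that the special part of the integral closure, $I^{-\rm sp}$, consists of the $g$ with $g^N \in \overline{\m I^N}$ for some $N \geq 1$.

\begin{cor}
Let $k$ be algebraically closed, and let $B$ be a solid $R$-algebra, for instance a big Cohen--Macaulay algebra in mixed characteristic. Then $IB \cap R \subseteq I + I^{-\rm sp}$ for every ideal $I$.
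\end{cor}

\begin{proof}
We may assume that $I \neq 0$. By Theorem~\ref{thm:solid}, it suffices to show that $\ssp{I} \subseteq I^{-\rm sp}$. Let $g \in \n IB'$ for a pointed solid algebra $(B',\n,\phi)$, and fix a nonzero $\gamma \in \phi(B')$. Then $\gamma g^N \in \phi(\n^N) I^N$ for all $N$.

Let $v$ be a Rees valuation of $\m I$. Letting $N$ grow shows that $v(g) \geq v(I)$. If $v(\m)>0$, then $v(\phi(\n^N)) > v(\gamma)$ for large $N$, so $v(g) > v(I)$. There are finitely many such $v$, so for large $N$ they all satisfy $v(g^N) \geq v(\m I^N)$. The ideals $\m I$ and $\m I^N$ have the same normalized blowup and the same Rees valuations. Hence $g^N \in \overline{\m I^N}$.
\end{proof}

\section{Tight closure}
We do not have a carrier for tight closure. However, Theorem~\ref{thm:solid} describes the $*$-reductions at each closed point, and over an uncountable field this is enough.

Let $k$ be an uncountable algebraically closed field of characteristic $p>0$. Let $A$ be a domain of dimension $d$ that is finitely generated over $k$, and let $I$ be a nonzero ideal of $R = A[X]$. A \emph{branch} at a maximal ideal $\m$ is a quotient $D$ of $\widehat{R_\m}$ by a minimal prime. Let $\ell^*(\m) \geq 1$ be the largest dimension of the spaces $ID/(ID \cap \ssp{(ID)})$, as $D$ runs over the branches at $\m$. If there is only one branch, this is the $*$-spread of $I_\m$. Let $Y_j$ be the Zariski closure of $\{ \m \mid \ell^*(\m) \geq j \}$.

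\begin{thm}\label{thm:tight}
Suppose that $n \geq d+1$, and that $n \geq j + \dim Y_j$ for every $j \geq 2$ with $Y_j \neq \emptyset$. Then $I$ has a $*$-reduction generated by $n$ elements.
\end{thm}

\begin{proof}
We work with closed points throughout. Let $s \in A$ be good for $I$. Let $U$ be the $k$-span of a finite generating set of $I$, and put $e = \dim U^n$. Call a pair $(f,\m)$, with $f \in U^n$ and $s \in \m$, \emph{bad} if $f$ does not generate a $*$-reduction of $I_\m$.

By \cite[Theorem 6.1]{HH}, $R$ has a completely stable test element $\gamma \neq 0$. So tight closure in $R_\m$ can be tested on the branches. By Theorem~\ref{thm:solid}, a pair $(f,\m)$ is bad exactly when $f$ fails to span one of finitely many quotients of $U$, each of dimension at most $\ell^*(\m)$. Hence, for fixed $\m$, the bad $f$ form a set of dimension at most $e - (n - \ell^*(\m) + 1)$.

On the other hand, by Krull's intersection theorem, $(f,\m)$ is bad if and only if
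\[
\gamma I^{[q]} \not\subseteq (f)^{[q]} + \m^N
\]
for some $N$ and some power $q$ of $p$. For fixed $q$ and $N$, this says that a finite linear system has no solution, and the coefficients of the system are polynomials in $f$ and in the coordinates of $\m$. So the bad pairs form a countable union of irreducible locally closed sets.

Let $S$ be one of these sets, and let $Y$ be the closure of its image in $\Spec R$. Choose $\m$ in the image with $j = \ell^*(\m)$ as small as possible. If $j \geq 2$, then $Y \subseteq Y_j$. If $j=1$, then $\dim Y \leq d$, because $s$ vanishes on $Y$. In both cases $j + \dim Y \leq n$. Considering the fiber of $S$ over $\m$, we find that
\[
\dim S \leq \dim Y + e - (n-j+1) < e.
\]

Next, $I_s$ is principal. So the pairs $(f,\m)$ with $s \notin \m$ and $(f)_\m \neq I_\m$ form a constructible set of dimension at most $(d+1) + (e-n) \leq e$. Hence, for $f$ in a dense open subset of $U^n$, there are only finitely many such $\m$. Since $k$ is uncountable, we can choose an $f$ in this open set that occurs in no bad pair.

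Proposition~\ref{prop:patch} now gives an $n$-generated ideal $J \subseteq I$ with $J_s = I_s$, and with $J_\m = (f)_\m$ whenever $s \in \m$. For each $q$, the containment $\gamma I^{[q]} \subseteq J^{[q]}$ holds at every maximal ideal, and so it holds in $R$. Thus $I \subseteq J^*$.
\end{proof}

We do not know whether Theorem~\ref{thm:tight} remains true when $k$ is countable.

\begin{thebibliography}{Man84}

\bibitem[DS10]{DS} M. K. Das and R. Sridharan, \emph{Good invariants for bad ideals}, J. Algebra \textbf{323} (2010), 3216--3229.

\bibitem[EE73]{EE} D. Eisenbud and E. G. Evans, Jr., \emph{Every algebraic set in $n$-space is the intersection of $n$ hypersurfaces}, Invent. Math. \textbf{19} (1973), 107--112.

\bibitem[Ep05]{Ep-spread} N. Epstein, \emph{A tight closure analogue of analytic spread}, Math. Proc. Cambridge Philos. Soc. \textbf{139} (2005), 371--383.

\bibitem[Ep10]{Ep-sp} N. Epstein, \emph{Reductions and special parts of closures}, J. Algebra \textbf{323} (2010), 2209--2225; arXiv:1002.2703.

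\bibitem[Fo64]{Fo} O. Forster, \emph{\"Uber die Anzahl der Erzeugenden eines Ideals in einem Noetherschen Ring}, Math. Z. \textbf{84} (1964), 80--87.

\bibitem[FO18]{FO} L. Fouli and B. Olberding, \emph{Generators of reductions of ideals in a local Noetherian ring with finite residue field}, Proc. Amer. Math. Soc. \textbf{146} (2018), 5051--5063.

\bibitem[Fu98]{Fu} W. Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem[Ho94]{Ho} M. Hochster, \emph{Solid closure}, Contemp. Math. \textbf{159} (1994), 103--172.

\bibitem[HH94]{HH} M. Hochster and C. Huneke, \emph{$F$-regularity, test elements, and smooth base change}, Trans. Amer. Math. Soc. \textbf{346} (1994), 1--62.

\bibitem[HV03]{HV} C. Huneke and A. Vraciu, \emph{Special tight closure}, Nagoya Math. J. \textbf{170} (2003), 175--183.

\bibitem[Ka94]{Ka} D. Katz, \emph{Generating ideals up to projective equivalence}, Proc. Amer. Math. Soc. \textbf{120} (1994), 79--83.

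\bibitem[Ly86]{Ly} G. Lyubeznik, \emph{A property of ideals in polynomial rings}, Proc. Amer. Math. Soc. \textbf{98} (1986), 399--400.

\bibitem[Man84]{Man} S. Mandal, \emph{On efficient generation of ideals}, Invent. Math. \textbf{75} (1984), 59--67.

\bibitem[Mat86]{Mat} H. Matsumura, \emph{Commutative ring theory}, Cambridge University Press, 1986.

\bibitem[MK78]{MK} N. Mohan Kumar, \emph{On two conjectures about polynomial rings}, Invent. Math. \textbf{46} (1978), 225--236.

\bibitem[NR54]{NR} D. G. Northcott and D. Rees, \emph{Reductions of ideals in local rings}, Proc. Cambridge Philos. Soc. \textbf{50} (1954), 145--158.

\bibitem[Pl83]{Pl} B. Plumstead, \emph{The conjectures of Eisenbud and Evans}, Amer. J. Math. \textbf{105} (1983), 1417--1433.

\bibitem[Qu76]{Qu} D. Quillen, \emph{Projective modules over polynomial rings}, Invent. Math. \textbf{36} (1976), 167--171.

\bibitem[Sa78]{Sa} A. Sathaye, \emph{On the Forster--Eisenbud--Evans conjectures}, Invent. Math. \textbf{46} (1978), 211--224.

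\bibitem[St72]{St} U. Storch, \emph{Bemerkung zu einem Satz von M. Kneser}, Arch. Math. \textbf{23} (1972), 403--404.

\bibitem[Su77]{Su} A. A. Suslin, \emph{On the structure of the special linear group over polynomial rings}, Math. USSR Izv. \textbf{11} (1977), 221--238.

\bibitem[Vr02]{Vr} A. Vraciu, \emph{$*$-independence and special tight closure}, J. Algebra \textbf{249} (2002), 544--565.

\end{thebibliography}

\end{document}
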